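\documentclass[reqno,10pt,a4paper]{amsart}
\usepackage[a4paper,left=24mm,right=24mm,top=27mm,bottom=30mm]{geometry}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathsf T}
\newcommand{\K}{\mathcal K}
\newcommand{\A}{\mathcal A}
\newcommand{\HH}{\mathscr H}
\newcommand{\PP}{\mathscr P}
\newcommand{\QQ}{\mathscr Q}
\newcommand{\eps}{\varepsilon}
\newcommand{\ls}{\lesssim}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\sa}{\mathsf a}
\newcommand{\cc}{\mathsf c}
\newcommand{\step}[1]{\medskip\noindent\textit{#1}}

\begin{document}

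\title[An island of stability near anti-de Sitter space]{Thermal stars and an island of stability near anti-de Sitter space for the spherically symmetric Einstein--Boltzmann system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the spherically symmetric Einstein--Boltzmann system for massive hard spheres with a negative cosmological constant. Its static Maxwell--J\"uttner solutions form a two-parameter family of stars. We prove that such a star is nonlinearly asymptotically stable if the second variation of the entropy at fixed mass and particle number is negative. Perturbations converge to a nearby star faster than any power of time. The condition holds for dilute stars and persists up to the first turning point. Away from turning points it is also necessary for stability. The estimates are uniform as the amplitude of the star tends to zero. Hence there is an open cone of initial data, with vertex at anti-de Sitter space, in which all small data generate future complete spacetimes without black holes, although no energy leaves through infinity. This establishes the conjectured existence of islands of stability for this matter model.
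\end{abstract}

\keywords{Einstein--Boltzmann system, anti-de Sitter space, island of stability, Maxwell--J\"uttner distribution, turning point principle}
\subjclass[2020]{35Q76, 35Q20, 83C05, 35B35}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
With reflecting conditions at infinity, anti-de Sitter space (AdS) is a closed container in which perturbations cannot disperse. Dafermos and Holzegel \cite{DH} conjectured that it is unstable. Bizo\'n and Rostworowski \cite{BR} found numerically that very small perturbations form black holes, and Moschidis \cite{Mo1,Mo2} proved the instability for two spherically symmetric matter models. On the other hand, Dias, Horowitz, Marolf and Santos \cite{DHMS} conjectured that there are open sets of data, accumulating at AdS, which never collapse. These are called \emph{islands of stability}. A sharper question is whether an island narrows to a cusp at AdS or contains an open cone \cite{DFLY,DY}. To our knowledge, no island has been proved to exist for all time in any Einstein--matter model.

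In this paper we construct an island which contains an open cone, for a spherically symmetric gas of massive particles undergoing elastic collisions. It is obtained from a nonlinear stability theorem for self-gravitating thermal equilibria. That theorem has no smallness assumption on the equilibrium, and it remains uniform when the equilibrium shrinks to AdS.

\subsection{The Einstein--Boltzmann system}
We set the speed of light, the gravitational constant and the particle mass equal to one, and take $\Lambda=-3$. The metric is
\[
-e^{2\mu(t,r)}dt^2+e^{2\lambda(t,r)}dr^2+r^2d\Omega^2 .
\]
As in \cite{RR}, the gas is described by $f(t,x,v)\ge0$, where $x\in\R^3$, $r=|x|$, and $v\in\R^3$ is the momentum in an orthonormal frame. Spherical symmetry means that $f(t,Ox,Ov)=f(t,x,v)$ for $O\in O(3)$. Put $\br v=(1+|v|^2)^{1/2}$, $\hat v=v/\br v$, $w=x\cdot v/r$, and
\[
(\rho_f,j_f,p_f)=\int_{\R^3}\Big(\br v,\,w,\,\frac{w^2}{\br v}\Big)f\,dv,\qquad m_f(r)=4\pi\int_0^r\rho_f\,s^2ds .
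\]
We drop the subscript when it is clear. With $A=e^{\mu-\lambda}$, the system reads
\begin{gather}
e^{-2\lambda}=1+r^2-\frac{2m}r,\qquad \lambda+\mu=-4\pi\int_r^\infty se^{2\lambda}(\rho+p)\,ds,\label{field}\\
\T_ff=e^\mu Q(f,f),\qquad \T_f=\partial_t+A\hat v\cdot\nabla_x-\mathsf F\cdot\nabla_v,\qquad
\mathsf F=e^{\lambda+\mu}\Big[\Big(1+\frac m{r^3}+4\pi p\Big)\br v-4\pi jw\Big]x.\label{EB}
\end{gather}
Its solutions satisfy
\begin{equation}\label{field2}
\mu'=e^{2\lambda}\Big(\frac m{r^2}+r+4\pi rp\Big),\qquad \dot\lambda=-4\pi re^{\lambda+\mu}j,\qquad \mathsf F=(\dot\lambda w+A\mu'\br v)\frac xr,
\end{equation}
as well as the remaining Einstein equation; see Lemma \ref{conservation}. Here $'=\partial_r$ and $\dot{}=\partial_t$. The conformal metric at infinity is that of AdS. Massive particles do not reach infinity, so $f$ needs no boundary condition.

The cross section is a fixed constant $\sigma>0$. Thus $Q(f,g)=Q^+(f,g)-f\nu[g]$, where
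\[
Q^+(f,g)=\sigma\int_{\R^3\times\mathbb S^2}Vf(v')g(v_*')\,d\omega\,dv_*,\qquad \nu[g]=4\pi\sigma\int_{\R^3}Vg(v_*)\,dv_*,
\]
and $V=(|\hat v-\hat v_*|^2-|\hat v\times\hat v_*|^2)^{1/2}\le2$. A collision conserves $v+v_*$ and $\br v+\br{v_*}$, and $\omega$ is the direction of $v'$ in the centre-of-momentum frame. In collision formulas, $f_*,f',f_*'$ are the values at $v_*,v',v_*'$. We use three classical facts \cite{CK,St}.
\begin{itemize}
\item[$\mathbf{(Q1)}$] $Q^+$ is symmetric. The measure $V\,d\omega\,dv_*\,dv$ is invariant under the exchange of the two particles and under the exchange of incoming and outgoing momenta.
\item[$\mathbf{(Q2)}$] The operators $\br vQ^+$ and $\br v\nu[\cdot]$ commute with Lorentz transformations. In particular, they obey the Leibniz rule for the boosts $\br v\nabla_v$.
\item[$\mathbf{(Q3)}$] A smooth $\phi$ with $\phi'+\phi_*'=\phi+\phi_*$ belongs to $\operatorname{span}\{1,v,\br v\}$.
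\end{itemize}
By convolution on the Lorentz group, $\mathbf{(Q3)}$ extends to locally integrable $\phi$ satisfying the relation almost everywhere.

\subsection{Thermal stars}
Let $\QQ=[0,\infty)\times(0,\infty)$. For $q=(\kappa,b)\in\QQ$ there is a unique static solution
\begin{equation}\label{star}
F_q=\kappa G,\qquad G=e^{-\beta E},\qquad E=e^{\mu_0(r)}\br v,\qquad \beta e^{\mu_0(0)}=b,
\end{equation}
where $\beta$ is a constant and $\lambda_0,\mu_0$ are the metric coefficients of $F_q$; see Lemma \ref{stars}. We call it a \emph{thermal star}, and write $F=F_q$ and $A_0=e^{\mu_0-\lambda_0}$. Its amplitude is $\kappa$ and its central temperature is $1/b$. For $\kappa=0$ the metric is AdS and $G=e^{-bH}$, where
\[
H=\br x\br v .
\]

\subsection{Conservation laws and the second variation of entropy}
The mass, the particle number and the entropy are
\[
M(f)=\int\br vf\,dz,\qquad N(f)=\int e^\lambda f\,dz,\qquad \mathcal S(f)=-\int e^\lambda f\log f\,dz,\qquad z=(x,v).
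\]
The first two are conserved. The linear responses at $F$ to a perturbation $h$ are denoted by
\begin{gather*}
\delta\lambda_h=e^{2\lambda_0}\frac{m_h}r,\qquad \delta\mu'_h=4\pi re^{2\lambda_0}p_h+\Big(2\mu_0'+\frac1r\Big)\delta\lambda_h,\qquad \delta\dot\lambda_h=-4\pi re^{\lambda_0+\mu_0}j_h,\\
\delta M_h=\int\br vh\,dz,\qquad \delta N_h=\int e^{\lambda_0}(h+\kappa G\,\delta\lambda_h)\,dz .
\end{gather*}
Let $\HH$ be the space of spherically symmetric functions in $L^2(G^{-1}dz)$, and let $\HH_0=\{h\in\HH:\delta M_h=\delta N_h=0\}$. Up to a negative factor, the second variation of $\mathcal S$ at fixed $M$ and $N$ is the restriction to $\HH_0$ of
\begin{equation}\label{form}
\A(h)=\int\frac{e^{\lambda_0}h^2}{\beta G}\,dz-\kappa\int_0^\infty A_0(2r\mu_0'+1)(\delta\lambda_h)^2\,dr;
\end{equation}
see Lemma \ref{second}.

\begin{definition}
The \emph{thermodynamically stable set} is
\[
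\PP=\{q\in\QQ:\A(h)>0\text{ for all }h\in\HH_0\setminus\{0\}\}.
\]
Let $h_1=\partial_\kappa(\kappa G)$, $h_2=\partial_bG$ and $J(q)=\delta M_{h_1}\delta N_{h_2}-\delta M_{h_2}\delta N_{h_1}$. We call $q$ a \emph{turning point} if $J(q)=0$.
\end{definition}
The Jacobian of $q\mapsto(M(F_q),N(F_q))$ is $\kappa J$. On a regular curve of stars with fixed particle number, the turning points are therefore the critical points of the mass.

\subsection{Related works}
We mention the results closest to ours.

$\bullet$ The evidence for islands of stability comes from perturbation theory and from numerical work on time-periodic solutions and boson stars \cite{DHMS,MR,BLL,CSW}. Dimitrakopoulos and Yang \cite{DY} gave a conditional argument that islands keep their relative size as the amplitude tends to zero. It concerns the time scale of the resonant approximation. Chatzikaleas and Smulevici \cite{CS} proved stability over exponentially long times for periodic solutions of model equations on a fixed AdS background. Holzegel and Smulevici \cite{HS} proved the stability of Schwarzschild--AdS for a spherically symmetric scalar field, in which case energy is absorbed by the horizon. See \cite[Section 1.4]{KM} for a recent account.

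$\bullet$ Asami and Yoo \cite{AY} computed the stars \eqref{star} numerically. They found turning points at both low and high energy, and left open the stability of the equilibria in between. Quadratic forms of the type \eqref{form} are classical for star clusters \cite{Ip,HLR}. The relation between thermodynamic and dynamical stability of relativistic stars was analyzed at the linear level in \cite{GSW}. Strain, Taylor and Velozo Ruiz \cite{STV} proved nonlinear stability of Maxwell--J\"uttner states for the massless Boltzmann equation on prescribed expanding spacetimes.

$\bullet$ For a nonrelativistic gas in a given confining potential, the collision frequency vanishes at spatial infinity. He, Ji and Li \cite[Section 4.2]{HJL} compensated for this in the linearized equation by means of the multiplier $x\cdot v$. He and Ji \cite{HJ} proved nonlinear stability in a harmonic potential, using the collision frequency averaged over orbits and weights that weaken in time as in \cite{DYZ}. We use relativistic versions of these three devices. We also use the iteration and the derivative cancellation of Rein and Rendall \cite{RR}, and Guo's scheme \cite{Guo} of combining an $L^2$ argument by contradiction with $L^\infty$ bounds along characteristics. For stability theory with tails heavier than Maxwellian, see \cite{GMM}.

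\subsection{Main difficulties and contributions}
Three points require new arguments.

\underline{(1). Uniformity at AdS.} For a star of amplitude $\kappa$, collisions and self-gravity both act on the time scale $1/\kappa$. Gravity therefore does not become small compared with dissipation as $\kappa\to0$. We obtain a basin of attraction of radius comparable to $\kappa$, which is what an open cone requires.

\underline{(2). Distant particles.} Particles far from the centre rarely collide, and the time-dependent metric changes their energy. We show that the averaged collision frequency at energy $E$ is at least $\kappa e^{-CE^{2/3}}$. Since $2/3<1$, the concave weight exponent $E^{3/4}$ absorbs this loss and also controls the quadratic gain term.

\underline{(3). No smoothing in the field equations.} The force $\mathsf F$ depends pointwise on $p$ and $j$, and we have no bounds on derivatives of $f$ that are uniform in time. The argument for large times uses only supremum norms. Compactness comes from a flux identity through the timelike cylinder swept out by a particle.

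\subsection{Notation and functional setting}
$(i)$ We write $a\ls b$ if $a\le Cb$, and $a\sim b$ if $a\ls b\ls a$. Constants may depend on $\sigma$ and on the weights. They are uniform for $q$ in compact subsets of $\QQ$, including those that meet $\{\kappa=0\}$.

$(ii)$ We put $\Gamma=(\br x\nabla_x,\br v\nabla_v)$ and
\[
\|f\|_\theta=\sup e^{\theta H^{3/4}}|f|\quad(\theta>0),\qquad \|f\|_*=\sup H^{10}|f| .
\]

$(iii)$ $\mathscr X$ is the space of smooth spherically symmetric functions on $\R^6$ such that, for each $k\ge0$, $\|\Gamma^kf\|_\theta<\infty$ for some $\theta>0$. A function $f\in\mathscr X$ is \emph{admissible} if $f\ge0$ and $2m_f/r<1+r^2$. It is \emph{$K$-bounded} if in addition $\|f\|_*\le K$ and $e^{-2\lambda}\ge\br x^2/K$, where $K\ge1$.

$(iv)$ A \emph{regular solution} is a smooth solution of \eqref{field}--\eqref{EB} which is admissible at each time, with the bounds defining $\mathscr X$ uniform on compact time intervals. By Proposition \ref{local}, every admissible datum generates a unique maximal regular solution.

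\subsection{Main results}
\subsubsection{Equilibria and turning points}
\begin{theorem}[Turning point principle]\label{thm1}
The set $\PP$ is relatively open in $\QQ$, contains $\{0\}\times(0,\infty)$, and is a union of connected components of $\{J\ne0\}$. If $J(q)\ne0$ and $q\notin\PP$, then $\A$ takes negative values on $\HH_0$.
\end{theorem}

\subsubsection{Nonlinear stability and the island}
\begin{theorem}[Nonlinear asymptotic stability]\label{thm2}
Let $\mathscr C\subset\PP$ be compact and let $\theta>0$. There are $\eps,\theta'>0$ and constants $C_k$ with the following property. Let $q=(\kappa,b)\in\mathscr C$ with $\kappa>0$, and let $f^\circ$ be admissible with
\[
\|f^\circ-F_q\|_\theta\le\eps\kappa .
\]
Then the regular solution with datum $f^\circ$ exists for all $t\ge0$. There is a thermal star $F_\infty$, with the mass and particle number of $f^\circ$, such that $\|F_\infty-F_q\|_\theta\le C_0\|f^\circ-F_q\|_\theta$ and
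\begin{equation}\label{decay}
\|f(t)-F_\infty\|_{\theta'}\le C_k(1+\kappa t)^{-k}\|f^\circ-F_q\|_\theta\qquad(t\ge0,\ k\in\mathbb N).
\end{equation}
The functions $\lambda,\mu$ converge uniformly at the same rate. The spacetime has no trapped sphere of symmetry and is future causally geodesically complete.
\end{theorem}

\begin{corollary}[A conical island of stability]\label{island}
For all $b,\theta>0$ there is $\eps>0$ such that the following holds. If
\[
0\le\phi\in\mathscr X,\qquad\|\phi-e^{-bH}\|_\theta<\eps,\qquad 0<\kappa<\eps,
\]
then $\kappa\phi$ is admissible and its solution satisfies the conclusions of Theorem \ref{thm2}. In particular, $\sup_{t\ge0}\|f(t)\|_*\ls\kappa$.
\end{corollary}

\begin{remark}
No derivative of the perturbation has to be small. The profiles in Corollary \ref{island} include compactly supported ones. By Theorem \ref{thm1}, Theorem \ref{thm2} applies to every star that can be joined to $\{\kappa=0\}$ without meeting a turning point.
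\end{remark}

\subsubsection{Necessity of the entropy condition}
\begin{theorem}[Nonlinear instability]\label{thm3}
Let $\kappa>0$, $J(q)\ne0$ and $q\notin\PP$. There are admissible data $f_n^\circ$, with the mass and particle number of $F_q$, such that $f_n^\circ-F_q\to0$ in $C_c^\infty(\R^6)$ and the maximal solutions satisfy
\[
\liminf_{n\to\infty}\ \sup_t\|f_n(t)-F_q\|_\theta>0\qquad\text{for every }\theta>0 .
\]
\end{theorem}

\begin{remark}
Spherical symmetry and collisions are both essential to our proofs. The conjecture for the vacuum equations and for scalar fields, as considered in \cite{DHMS}, is not addressed here. We make no claim at the turning points, and their existence is known to us only from the numerical work \cite{AY}.
\end{remark}

\subsection{Ideas and strategies}
The proof of Theorem \ref{thm2} has three steps.

\underline{(1). Reduction to bounded energies.} We compare the perturbation with a barrier that decays in time. By the bound on the averaged collision frequency, the comparison cannot fail first at high energy. If it fails at bounded energy, rescaling gives a sequence of almost linear solutions on longer and longer past intervals, which do not tend to zero at the final time.

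\underline{(2). Vanishing dissipation.} If such a sequence produces no entropy in the limit, its weak limits are static, and the conservation laws force them to vanish. The flux identity turns this into uniform convergence to zero.

\underline{(3). Positivity.} The form $\A$ is bounded and asymptotically nonincreasing, so the dissipation is small on some long interval in the past. By (2), $\A$ is small at the end of that interval. Since $\A\ge0$, little dissipation is left afterwards, and a second use of (2) gives a contradiction.

\subsection{Organization of the paper}
Section 2 constructs the stars and proves Theorem \ref{thm1}. Sections 3 and 4 contain the field and collision estimates, and Section 5 the local theory. Section 6 carries out steps (2) and (3). Theorem \ref{thm2} and Corollary \ref{island} are proved in Section 7, and Theorem \ref{thm3} in Section 8. The appendix proves an inequality for the gain term.

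\section{Thermal stars and turning points}

\subsection{Construction of the stars}
\begin{lemma}[The static family]\label{stars}
For each $q\in\QQ$ there is a unique admissible static solution of the form \eqref{star}. It satisfies
\begin{equation}\label{starbounds}
\frac b\beta\br x\le e^{\mu_0}\le e^{-\lambda_0}\le\br x,\qquad \mu_0'>0\ \text{ for }r>0 .
\end{equation}
The number $\beta$ is continuous in $q$, and $q\mapsto G$ is $C^1$ in each norm $\|\cdot\|_\theta$.
\end{lemma}
\begin{proof}
We have $Q(G,G)=0$, and $E$ is conserved by a static metric. So we only need to solve for $y=\beta e^{\mu_0}$ the equation
\begin{equation}\label{ode}
y'/y=e^{2\lambda_0}(m/r^2+r+4\pi rp),\qquad y(0)=b,
\end{equation}
where $m,p,\lambda_0$ are computed from $\kappa e^{-y\br v}$. A contraction argument gives a unique solution near $r=0$, smooth in $q$. Smoothness in $x$ follows inductively from \eqref{ode} and
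\begin{equation}\label{mr3}
m/r^3=4\pi\int_0^1\rho(sx)s^2ds .
\end{equation}
While the solution exists, $y'/y\ge re^{2\lambda_0}\ge r/(1+r^2)$. Hence $y\ge b\br x$ and
\[
0\le\big(\log(ye^{\lambda_0})\big)'=4\pi re^{2\lambda_0}(\rho+p)\le4\pi(\rho+p)\,y'/y .
\]
Since $\rho+p$ is an exponentially decaying function of $y$, the product $ye^{\lambda_0}$ is bounded, locally uniformly in $q$. Thus $\lambda_0$ is bounded above and the solution is global. Put $\beta=\lim_{r\to\infty}ye^{\lambda_0}$ and $e^{\mu_0}=y/\beta$. This gives \eqref{field} and \eqref{starbounds}.

The pair $(\partial_q\log y,\partial_qm)$ solves a linear system whose coefficients and source are $O(r^{-4})$ at infinity. It is therefore bounded, locally uniformly in $q$, and the last assertions follow.
\end{proof}

In particular, $H\ls E\le H$, and $E$ attains its minimum only at $z=0$. Integration by parts in $w$ and \eqref{field} give
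\begin{equation}\label{thermo}
\int G\,dv=\beta e^{\mu_0}p_G,\qquad \beta e^{\mu_0}\int w^2G\,dv=\rho_G+p_G,\qquad(\lambda_0+\mu_0)'=4\pi\kappa re^{2\lambda_0}(\rho_G+p_G).
\end{equation}

\subsection{Static modes and the proof of Theorem \ref{thm1}}
Consider functions
\begin{equation}\label{ansatz}
h=G(\sa+\cc(r)E),\qquad \sa\in\R,\quad \cc\in C^1(0,\infty),\quad \cc'\in L^1(0,\infty).
\end{equation}
We call $h$ a \emph{static mode} if $\cc'+\kappa\beta\,\delta\mu_h'=0$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{mbound}
|m_g(r)|\ls\min(r^{3/2},1)\|g\|_{\HH}.
\end{equation}
Hence $\delta M$, $\delta N$ and the bilinear form $\A(\cdot,\cdot)$ are bounded on $\HH$. The two functionals are linearly independent, because $1$ and $\br v$ are.

\begin{lemma}[Static modes]\label{modes}
The static modes form a two-dimensional space with basis $h_1,h_2$. A function $h\in\HH$ is a static mode if and only if $\A(h,g)=0$ for all $g\in\HH_0$. In particular, $\HH_0$ contains a nonzero static mode if and only if $J(q)=0$.
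\end{lemma}
\begin{proof}
Differentiating \eqref{ode} in $q$ shows that $h_1,h_2$ are static modes, with $(\sa,\cc(0))=(1,0)$ and $(0,-\beta/b)$. For $h$ as in \eqref{ansatz} we have $|\delta\mu_h'(r)|\ls r(|\sa|+\sup_{[0,r]}|\cc|)$. By Gronwall's inequality a static mode is determined by $(\sa,\cc(0))$. This proves the first and last claims.

For $h$ as in \eqref{ansatz} and $g\in\HH$, \eqref{thermo} gives
\[
p_h=\sa p_G+\frac\cc\beta(\rho_G+p_G),\qquad \delta N_g=\int e^{\lambda_0}g\,dz+4\pi\kappa\beta\int_0^\infty re^{3\lambda_0+\mu_0}p_Gm_g\,dr .
\]
Moreover,
\[
\beta\A(h,g)=\sa\int e^{\lambda_0}g\,dz+\int_0^\infty e^{\lambda_0+\mu_0}\Big[\cc\,m_g'-\kappa\beta\Big(2\mu_0'+\frac1r\Big)\delta\lambda_h\,m_g\Big]dr .
\]
Integrating the term with $m_g'$ by parts, we obtain
\begin{equation}\label{pairing}
\beta\A(h,g)=\sa\,\delta N_g+\cc(\infty)\,\delta M_g-\int_0^\infty e^{\lambda_0+\mu_0}(\cc'+\kappa\beta\,\delta\mu_h')\,m_g\,dr .
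\end{equation}
Thus $\A(h,\cdot)$ vanishes on $\HH_0$ if $h$ is a static mode.

Conversely, let $h\in\HH$ have this property. Then $\beta\A(h,\cdot)=\sa\,\delta N+\cc_\infty\delta M$ for some constants $\sa,\cc_\infty$. By Fubini's theorem, $h$ has the form \eqref{ansatz} with
\[
e^{\lambda_0+\mu_0}\cc=\cc_\infty+\kappa\beta\int_r^\infty e^{\lambda_0+\mu_0}\Big[\Big(2\mu_0'+\frac1s\Big)\delta\lambda_h+4\pi\sa se^{2\lambda_0}p_G\Big]ds .
\]
So the integral in \eqref{pairing} vanishes for every $g$. Since $m_g$ can be any function in $C_c^\infty(0,\infty)$, $h$ is a static mode.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Use the variable $g=(e^{\lambda_0}/\beta G)^{1/2}h$, which ranges over the spherically symmetric functions in $L^2(\R^6)$. Then $\A(h)=\|g\|^2-\kappa\|\mathsf B_qg\|^2_{L^2(dr)}$, where
\[
\mathsf B_qg=\big(A_0(2r\mu_0'+1)\big)^{1/2}\delta\lambda_h .
\]
By \eqref{mbound}, the kernel of $\mathsf B_q$ has $L^2(dz)$ norm $O(r^{-1}\br r^{-1}\min(r^{3/2},1))$. Hence $\mathsf B_q$ is Hilbert--Schmidt, and it is continuous in $q$ by dominated convergence. The orthogonal projection $\Pi_q$ onto the image of $\HH_0$ is also continuous in $q$.

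Therefore the largest eigenvalue $\omega(q)$ of $\kappa\Pi_q\mathsf B_q^*\mathsf B_q\Pi_q$ is continuous. It vanishes at $\kappa=0$, and $\PP=\{\omega<1\}$. By Lemma \ref{modes}, $1$ is an eigenvalue exactly when $J(q)=0$. Thus $\{J\ne0\}$ is the disjoint union of the open sets $\PP$ and $\{J\ne0,\ \omega>1\}$. On the latter, $\A$ takes negative values on $\HH_0$.
\end{proof}

\subsection{The second variation}
\begin{lemma}\label{second}
Let $\kappa>0$ and $\mathcal F=\beta M-(1+\log\kappa)N-\mathcal S$. For $h\in\HH\cap C_c^\infty$,
\[
\mathcal F(F+s\kappa h)=\mathcal F(F)+\tfrac12\kappa\beta s^2\A(h)+O(s^3),
\]
uniformly for $h$ in bounded subsets of a finite-dimensional space.
\end{lemma}
\begin{proof}
For $f=F+s\kappa h$ we have $e^\lambda=e^{\lambda_0}(1-2s\kappa\,\delta\lambda_h)^{-1/2}$ and
\[
f\log(f/\kappa)-f=-(1+\beta E)F-s\kappa\beta Eh+\frac{s^2\kappa h^2}{2G}+O(s^3).
\]
By \eqref{thermo}, $4\pi r^2e^{\lambda_0}\int(1+\beta E)F\,dv=\beta re^{-2\lambda_0}(e^{\lambda_0+\mu_0})'$. The coefficient of $s$ in $\mathcal F$ is therefore $\kappa\beta[\delta M_h-\int(e^{\lambda_0+\mu_0}m_h)'dr]=0$. The coefficient of $s^2$ is
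\[
\frac\kappa2\int\frac{e^{\lambda_0}h^2}G\,dz-\kappa^2\beta\int_0^\infty\Big[\frac{e^{3\lambda_0+\mu_0}}r\,m_hm_h'+\frac32(\lambda_0+\mu_0)'rA_0(\delta\lambda_h)^2\Big]dr .
\]
After an integration by parts, the first term in the bracket becomes $-\frac12(3\lambda_0'+\mu_0'-1/r)rA_0(\delta\lambda_h)^2$. The sum is $\frac12\kappa\beta\A(h)$.
\end{proof}

\section{Field estimates and the perturbation equation}

\subsection{Local conservation laws and bounds on the fields}
\begin{lemma}[Conservation laws]\label{conservation}
A regular solution satisfies \eqref{field2} and
\begin{equation}\label{balance}
\partial_tm=-4\pi r^2Aj,\qquad \partial_tj+Ap'=-\frac{2A}r(p-p_\perp)-A\mu'(\rho+p)-2\dot\lambda j,
\end{equation}
where $2p_\perp=\int(|v|^2-w^2)\br v^{-1}f\,dv$. The vector field $\T_f$ is divergence free for the measure $e^\lambda dt\,dz$, and $M,N$ are constant.
\end{lemma}
\begin{proof}
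The formula for $\mu'$ follows from \eqref{field}. Put $\tilde\lambda=-4\pi re^{\lambda+\mu}j$, so that $\mathsf F=(\tilde\lambda w+A\mu'\br v)x/r$. Testing \eqref{EB} with $\br v$ gives
\[
\partial_t\rho+Ar^{-2}(r^2j)'+2A\mu'j+\tilde\lambda(\rho+p)=0 .
\]
Since $\tilde\lambda(\rho+p)=-A(\lambda+\mu)'j$, this reads $\partial_t\rho+r^{-2}(r^2Aj)'=0$. The formula for $\partial_tm$ follows, and hence $\dot\lambda=\tilde\lambda$. Testing with $w$ gives the second identity in \eqref{balance}. Finally, \eqref{field2} shows that $\partial_te^\lambda+\nabla_x\cdot(e^\mu\hat v)-e^\lambda\nabla_v\cdot\mathsf F=0$, which also gives the conservation of $N$.
\end{proof}
The identities \eqref{balance} say that the stress-energy tensor is divergence free. The angular Einstein equation then follows from \eqref{field}, \eqref{field2} and the contracted Bianchi identity.

\begin{lemma}[Field estimates]\label{fields}
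Write $\T_f=\partial_t+X_f\cdot\Gamma$. If $f,\tilde f$ are $K$-bounded, then, with constants depending only on $K$,
\begin{equation}\label{lipschitz}
e^\mu\sim e^{-\lambda}\sim\br x,\qquad |X_f-X_{\tilde f}|+|\lambda-\tilde\lambda|+|\mu-\tilde\mu|\ls\|f-\tilde f\|_*,
\end{equation}
where $\tilde\lambda,\tilde\mu$ belong to $\tilde f$. For $k\ge1$,
\begin{equation}\label{tame}
|\Gamma^kX_f|\le C(\br x+\|\Gamma^kf\|_*),\qquad|\Gamma^ke^\mu|\le C\br x,
\end{equation}
where $C$ depends on $k$, $K$ and the norms $\|\Gamma^if\|_*$ with $i<k$.
\end{lemma}
\begin{proof}
For any $g$ we have $|\rho_g|+|j_g|+|p_g|\ls\br x^{-10}\|g\|_*$ and $|m_g|/r^3\ls\br x^{-3}\|g\|_*$. By \eqref{field}, the differences of $\lambda$ and of $\mu$ are $O(\br x^{-3}\|f-\tilde f\|_*)$. Since $X_f=(A\hat v/\br x,-\mathsf F/\br v)$, this gives \eqref{lipschitz}. For \eqref{tame}, differentiate the identities
\begin{gather*}
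px=\int(x\cdot v)\hat vf\,dv,\qquad jwx=(x\cdot v)\int uf(x,u)\,du,\\
\nabla\lambda=e^{2\lambda}(4\pi\rho-m/r^3-1)x,\qquad\nabla(\lambda+\mu)=4\pi e^{2\lambda}(\rho+p)x,
\end{gather*}
using \eqref{mr3} for $r\le1$ and $m'=4\pi r^2\rho$ for $r\ge1$.
\end{proof}

\subsection{The equation for the perturbation}
Let $f=\kappa(G+h)$ be a regular solution with $\|h\|_*$ small. By \eqref{starbounds} it is $K$-bounded for a fixed $K$. From \eqref{field2},
\begin{equation}\label{TE}
\T_fE=-e^{\mu_0}\Big[A(\mu'-\mu_0')w+\dot\lambda\frac{w^2}{\br v}\Big],\qquad|\T_fE|\ls\kappa\|h\|_*E .
\end{equation}
We have $\T_fh=\kappa e^\mu Q(G+h,G+h)+\beta G\,\T_fE$. Expanding $e^{2\lambda}=e^{2\lambda_0}(1-2\kappa\,\delta\lambda_h)^{-1}$, we find
\begin{equation}\label{pert}
\T_fh+\kappa\nu h=\kappa(\K h+\mathcal N),\qquad\nu=e^{\mu_0}\nu[G],
\end{equation}
where
\begin{align}
\K h&=2e^{\mu_0}Q^+(h,G)-e^{\mu_0}G\,\nu[h]-\beta e^{\mu_0}G\Big(A_0\,\delta\mu_h'\,w+\delta\dot\lambda_h\frac{w^2}{\br v}\Big),\label{K}\\
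\mathcal N&=e^\mu Q(h,h)+(e^\mu-e^{\mu_0})\big(Q(h,G)+Q(G,h)\big)+O(\|h\|_*^2)EG.\label{N}
\end{align}
The function $\nu$ is bounded, and the last two terms of \eqref{K} are $O(\|h\|_*)EG$.

\section{Degenerate collision frequency and weighted gain estimates}

\subsection{A virial inequality and averaged damping}
The following is an AdS version of the use of $x\cdot v$ in \cite{HJL}.
\begin{lemma}[Virial inequality]\label{virial}
Let $\chi=-H^{-1/3}x\cdot v$. If $f$ is $K$-bounded, then
\[
|\chi|\le H^{2/3},\qquad|\T_fH|\le C_KH,\qquad\T_f\chi\ge\br x-C_KH^{2/3}.
\]
\end{lemma}
\begin{proof}
In AdS, $\T_0=\partial_t+\br x^2\hat v\cdot\nabla_x-\br vx\cdot\nabla_v$. Hence $\T_0H=0$ and $\T_0(x\cdot v)=\br v-\br x^2/\br v$. Since $s^3\ge s-1$ for $s\ge0$,
\[
\T_0\chi=H^{2/3}\big[(\br xH^{-2/3})^3-\br x^{-1}\big]\ge\br x-2H^{2/3}.
\]
Now use $|X_f-X_0|\ls K$, $|\Gamma H|\ls H$ and $|\Gamma\chi|\ls H^{2/3}$.
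\end{proof}
In particular, characteristics of $\T_f$ do not escape to infinity while $f$ is $K$-bounded.

For $v_*\cdot v\le0$ one has $V\ge|\hat v|+|\hat v_*\cdot v|/|v|$. Therefore, with $a=e^{\mu_0}$,
\begin{equation}\label{nulower}
\nu\ge e^{-C\br x}\ \text{ everywhere},\qquad\nu\gtrsim a^{-1/2}e^{-\beta a}\ \text{ for }|v|\ge1 .
\end{equation}

\begin{corollary}[Averaged damping]\label{damping}
Let $f$ be $K$-bounded on $[t_0,t]$. Along a characteristic of $\T_f$ on which $E\le\bar E$,
\[
\int_s^t\nu\ge\lfloor t-s\rfloor e^{-C\bar E^{2/3}}\quad(t_0\le s\le t),\qquad \kappa\int_{t_0}^te^{-\kappa\int_s^t\nu}ds\ls e^{C\bar E^{2/3}},\qquad \kappa\int_{t_0}^t\nu e^{-\kappa\int_s^t\nu}ds\le1 .
\]
\end{corollary}
\begin{proof}
By Lemma \ref{virial}, the integral of $\br x$ over a unit time interval is $O(\bar E^{2/3})$. The first bound follows from \eqref{nulower} and Jensen's inequality. The second follows by summing a geometric series, and the third by direct integration.
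\end{proof}

\subsection{The gain terms}
We use the following inequality, proved in Lemma \ref{carleman}. For $\Phi\ge0$,
\begin{equation}\label{carl}
\int V\Phi(\br{v'},v_*')\,d\omega\,dv_*\le\frac{8\pi}{\br v}\int_{\R^3}\frac{du}{|v-u|}\int_{\max(1,\br v+1-\br u)}^\infty\ell\,\Phi(\ell,u)\,d\ell .
\end{equation}

\begin{lemma}[Linear gain]\label{lingain}
Let $B=e^{-\phi(E)}$. Suppose that there are $c,C_1>0$ such that
\[
c(E_2^{3/4}-E_1^{3/4})\le\phi(E_2)-\phi(E_1)\le\tfrac34\beta(E_2-E_1)+C_1\qquad\text{for }E_2\ge E_1\ge\min E .
\]
Then $e^{\mu_0}Q^+(B,G)\ls(E^{-3/4}\nu+e^{-\beta E/2})B$. Consequently, $|h|\le B$ implies
\[
|\K h|\ls(E^{-3/4}\nu+e^{-\beta E/2})B+\|h\|_*EG .
\]
The constants depend on $\phi$ only through $c$ and $C_1$.
\end{lemma}
\begin{proof}
Put $a=e^{\mu_0}\gtrsim1$ and $\eta=a(\br u-1)$, so that $G(x,u)=e^{-\beta a-\beta\eta}$. The hypothesis gives
\[
a^{-2}\int_{\max(a,E-\eta)}^\infty se^{-\phi(s)}ds\ls a^{-2}\big(E\eta e^{3\beta\eta/4}+E^{5/4}\big)B\ls\br v^2E^{-3/4}e^{7\beta\eta/8}B .
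\]
Hence, by \eqref{carl},
\[
Q^+(B,G)\ls E^{-3/4}Be^{-\beta a}\int\frac{\br v}{|v-u|}e^{-\beta\eta/8}du .
\]
Let $|v|\ge1$. The region $|u|\le|v|/2$ contributes $O(a^{-3/2})$ to the integral. In its complement $\eta\gtrsim a|u|$ and $\br v\ls|u|$, so that region contributes $O(e^{-c'a})$ with $c'>0$. The claim follows from \eqref{nulower}. For $|v|\le1$ the integral is bounded, and $ae^{-\beta a}\ls e^{-\beta E/2}$ because $E\le\sqrt2a$.
\end{proof}

\begin{lemma}[Quadratic gain]\label{quadgain}
Fix $x$. Let $a\sim\br x$, $\xi=(a\br v)^{3/4}$, $L\ge0$ and
\[
B=e^{-\phi(\xi)+L\chi},\qquad \tfrac9{10}\theta\le\frac{d\phi}{d\xi}\le\theta\ \text{ on }[0,\infty).
\]
Then $\br x\big(Q^+(B,B)+B\nu[B]\big)\ls e^{-\phi(0)}B$. The constant is independent of $x$ and $\phi$, and locally uniform in $\theta>0$ and $L$.
\end{lemma}
\begin{proof}
The bound on $\nu[B]$ is immediate. In $Q^+(B,B)$ it suffices, by symmetry, to consider collisions with $\br{v_*'}\le\br{v'}$. Since $\br v\le\br{v'}+\br{v_*'}$, concavity gives $(\xi-\xi')_+\le\frac34\xi_*'$. Hence
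\begin{equation}\label{superadd}
\phi(\xi')+\phi(\xi_*')-\phi(\xi)\ge\phi(0)+\tfrac3{20}\theta\big[\xi_*'+(\xi'-\xi)_+\big].
\end{equation}
Regard $\chi$ as a function of $P=\br x(\br v,v)$, extended to the forward light cone. Its gradient is $O((P^0)^{-1/3})$. Also
\[
|P-P'|=|P_*-P_*'|\ls H_*+H_*'=H'-H+2H_*' .
\]
Integrating along the segment from $P$ to $P'$, we obtain, for any $\delta>0$,
\[
|\chi-\chi'|+|\chi_*'|\le C\big[(H'-H)_+(H')^{-1/3}+(H_*')^{2/3}\big]\le\delta\big[\xi_*'+(\xi'-\xi)_+\big]+C_\delta .
\]
With \eqref{superadd} this gives $B'B_*'\ls e^{-\phi(0)}B\exp\big(-\frac\theta{10}[\xi_*'+(\xi'-\xi)_+]\big)$. Insert this bound in \eqref{carl}. The $\ell$ integral is $O(\br v^2)$, and the $u$ integral is then $O(\br v^{-1}e^{-ca^{3/4}})$.
\end{proof}

\section{Local existence and continuation}
\begin{proposition}\label{local}
Every admissible datum generates a unique regular solution on a maximal interval $[0,T)$. If $f(t)$ is $K$-bounded and $\|f(t)\|_\theta\le K$ on $[0,T)$ for some $K$ and $\theta>0$, then $T=\infty$.
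\end{proposition}
\begin{proof}
\step{Step 1: A supersolution.}
Derivatives of $X_f$ grow like $\br x$, and we absorb this growth with $\chi$. Given $K,L,\theta$ and a bounded time interval, put
\[
W(t,z)=\exp\big(-\theta e^{-C_1t}H^{3/4}+L\chi\big).
\]
If $C_1=C_1(K)$ is large, Lemmas \ref{virial} and \ref{quadgain} give, for all $2K$-bounded $f$,
\begin{equation}\label{super}
\T_fW\ge(L\br x-C)W,\qquad\br x\big(Q^+(W,W)+W\nu[W]\big)\le CW .
\end{equation}
Thus an inequality $|\T_fg|\le(L\br x+C)|g|+\alpha(t)W$ implies
\begin{equation}\label{compare}
\frac d{dt}\frac{|g|}W\le C\frac{|g|}W+\alpha(t)\quad\text{along characteristics.}
\end{equation}

\step{Step 2: Existence and uniqueness.}
Let the datum $f^\circ$ at time $t_0$ be $K$-bounded, with $|(f^\circ,\Gamma f^\circ)|\le C_0W(t_0)$ and $C_0\ge1$. Such a bound holds if $\theta$ is small. Put $f_0(t)=f^\circ$ and solve
\begin{equation}\label{iteration}
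\T_{f_n}f_{n+1}+e^{\mu_n}\nu[f_n]f_{n+1}=e^{\mu_n}Q^+(f_n,f_n),\qquad f_{n+1}(t_0)=f^\circ .
\end{equation}
In this proof, $\mu_n$ is the metric coefficient of $f_n$. The iterates are nonnegative and spherically symmetric. Suppose that $f_n$ is $2K$-bounded and $|(f_n,\Gamma f_n)|\le2C_0W$. Commutators of the fields $\Gamma$ are bounded combinations of these fields. By \eqref{tame}, $\mathbf{(Q2)}$ and \eqref{super}, the function $g=(f_{n+1},\Gamma f_{n+1})$ satisfies
\[
|\T_{f_n}g|\le(L\br x+C)|g|+CW,
\]
provided $L$ is large in terms of $K$ alone. By \eqref{compare}, $|g|\le2C_0W$ for a short time. Then \eqref{iteration} gives
\begin{equation}\label{itertime}
\|f_{n+1}(t)-f^\circ\|_*\le C(t-t_0),
\end{equation}
so $f_{n+1}$ is $2K$-bounded for a short time. The induction closes on an interval whose length depends only on $K$, $W$ and $C_0$.

Higher derivatives are bounded on the same interval, by induction on the order $k$. Choose a weight $W_k$ as in Step 1, with larger $L=L_k$ and smaller $\theta$. We require that it dominate, up to a constant, both $\Gamma^kf^\circ$ and $\br x$ times all lower derivatives of the iterates. Then
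\[
|\T_{f_n}\Gamma^kf_{n+1}|\le L_k\br x|\Gamma^kf_{n+1}|+C\big(1+\|\Gamma^kf_n/W_k\|_\infty\big)W_k .
\]
This is linear in the highest derivatives, so \eqref{compare} gives a bound independent of $n$. Finally, by \eqref{lipschitz},
\[
|\T_{f_n}(f_{n+1}-f_n)|\le C|f_{n+1}-f_n|+C\|(f_n-f_{n-1})/W\|_\infty W .
\]
Hence the iterates converge, and by interpolation their limit is a regular solution. The same difference estimate proves uniqueness.

\step{Step 3: Continuation.}
Suppose that the stated bounds hold and $T<\infty$. Following \cite{RR}, we correct the spatial derivatives. Put
\[
D_i=\partial_{x_i}+c_i\cdot\nabla_v,\qquad c_i=4\pi e^{2\lambda}\br v\,j\,\frac{x_ix}r,\qquad\tilde\Gamma=(\br xD,\br v\nabla_v).
\]
The coefficients are smooth, because $jx/r=\int vf\,dv$. Also $|\tilde\Gamma g|\sim|\Gamma g|$, with constants depending on $K$. We have
\[
[\T_f,D_i]=-(\partial_{x_i}A)\hat v\cdot\nabla_x+(\partial_{x_i}\mathsf F+\T_fc_i)\cdot\nabla_v+c_i\cdot[\T_f,\nabla_v].
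\]
Derivatives of $\rho,j,p$ occur only in the middle term. There they add up to
\[
4\pi\Big[e^{\lambda+\mu}(p'\br v-j'w)+e^{2\lambda}(\br v\partial_tj+Awj')\Big]\frac{x_ix}r=4\pi e^{2\lambda}\br v(\partial_tj+Ap')\frac{x_ix}r .
\]
By \eqref{balance} this is $O_K(\br v)$. Hence $|[\T_f,\tilde\Gamma]g|\le C_K\br x|\tilde\Gamma g|$.

Take $W$ on $[0,T+1]$ with $L$ large and $\theta$ small, so that $f\ls W$ on $[0,T)$ and $|\Gamma f(0)|\ls W(0)$. Then
\[
|\T_f\tilde\Gamma f|\le L\br x|\tilde\Gamma f|+C\big(1+\|\tilde\Gamma f/W\|_\infty\big)W .
\]
On any interval $[0,t_0]$ where $\|\Gamma f/W\|_\infty$ is bounded, Gronwall's inequality bounds it by a constant independent of $t_0<T$. So Step 2 can be repeated with a fixed step length, and the solution extends beyond $T$. This is a contradiction.
\end{proof}

\section{Compactness and rigidity under the conservation constraints}

\begin{definition}
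A \emph{small sequence at $q$} consists of parameters $q_n=(\kappa_n,b_n)\to q$ with $\kappa_n>0$, and of regular solutions
\[
f_n=\kappa_n(G_n+\eps_nu_n)\quad\text{on }[-\tau_n,0]
\]
with the mass and particle number of $F_{q_n}=\kappa_nG_n$, such that $0<\eps_n\to0$, $\kappa_n\tau_n\to\infty$, and $\sup_{n,t}\|u_n(t)\|_\theta<\infty$ for some $\theta>0$.
\end{definition}
The limit $\kappa=0$ is allowed. The aim of this section is the following result.

\begin{proposition}[Vanishing of small sequences]\label{liouville}
If $q\in\PP$, every small sequence at $q$ satisfies $\|u_n(0)\|_*\to0$.
\end{proposition}

Below, $E,G,\nu,\K,\A$ and the linear responses refer to the limit star, $E_n,\beta_n$ refer to $F_{q_n}$, and $\T_n,\lambda_n,A_n$ refer to $f_n$. We put $I_n(S)=[-S/\kappa_n,0]$. By \eqref{pert} and the conservation laws,
\begin{equation}\label{approx}
\T_nu_n+\kappa_n\nu u_n=\kappa_n(\K u_n+o(1)),\qquad\delta M_{u_n}=0,\qquad\delta N_{u_n}=o(1),
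\end{equation}
uniformly in $t$ and locally uniformly in $z$. By \eqref{lipschitz}, $X_{f_n}-X_F\to0$ and $E_n/E\to1$ uniformly. By \eqref{TE}, $|\T_nE_n|\ls\kappa_n\eps_nE_n$. Therefore, for fixed $S$,
\begin{equation}\label{Econst}
E\text{ changes by a factor }1+o(1)\text{ along characteristics of }\T_n\text{ over }I_n(S).
\end{equation}

\subsection{Solutions without dissipation}
Define
\[
\Delta u=u'G_*'+G'u_*'-uG_*-Gu_*,\qquad d(u)=\int V|\Delta u|^2\,d\omega\,dv_*\,dz .
\]
By $\mathbf{(Q1)}$, $d(u)\ls\|u\|_{L^2}^2\ls\|u\|_*^2$.

\begin{lemma}[Rigidity]\label{rigid}
Let $u$ be spherically symmetric with $|u|\ls e^{-\theta H^{3/4}}$ on $(-1,0)\times\R^6$. Suppose that $\T_Fu=\kappa(\K-\nu)u$ in distributions and that $\Delta u=0$ almost everywhere. Then $u$ is independent of $t$ and is a static mode.
\end{lemma}
\begin{proof}
By $\mathbf{(Q3)}$ and symmetry, $u=G(\sa+\mathsf bw+\cc E)$, with coefficients depending on $(t,r)$. The collision terms cancel, and the equation becomes
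\[
\T_F(\sa+\mathsf bw+\cc E)+\kappa\beta e^{\mu_0}\Big(A_0\,\delta\mu_u'\,w+\delta\dot\lambda_u\frac{w^2}{\br v}\Big)=0 .
\]
Here
\[
\T_FE=0,\qquad\T_Fr=\frac{A_0w}{\br v},\qquad\T_Fw=A_0\Big(\frac{\br v^2-1-w^2}{r\br v}-\mu_0'\br v\Big).
\]
The functions $1$, $w$, $\br v$, $1/\br v$, $w/\br v$, $w^2/\br v$ are linearly independent. The coefficient of $1/\br v$ gives $\mathsf b=0$. The coefficients of $1$, $w/\br v$ and $\br v$ then give $\partial_t\sa=\sa'=\partial_t\cc=0$. The coefficient of $w$ gives $\cc'+\kappa\beta\,\delta\mu_u'=0$. Since $|\delta\mu_u'|\ls r\br r^{-5}$, we have $\cc'\in L^1$. Thus $\cc$ is continuous, and the last equation shows that it is $C^1$.
\end{proof}

\subsection{From small dissipation to uniform convergence}
The next proof uses a flux weighted by a relative radial velocity, in the spirit of Bony's one-dimensional estimate \cite{Bo}.

\begin{lemma}[Observability]\label{observe}
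Let $J(q)\ne0$. If a small sequence at $q$ satisfies
\begin{equation}\label{nodiss}
\kappa_n\int_{I_n(S)}d(u_n)\,dt\to0\qquad\text{for every }S>0,
\end{equation}
then $\|u_n(0)\|_*\to0$.
\end{lemma}
\begin{proof}
Let $Z_n(s)$ be the characteristic of $\T_n$ with $Z_n(t)=z$, and put
\[
\mathcal I_n(t,z)=\int_{t-1}^te^{-\kappa_n\int_s^t\nu(Z_n)}(\K u_n)(s,Z_n(s))\,ds .
\]
The integrand is uniformly bounded, by Lemma \ref{lingain}.

\step{Step 1: A unit time interval.}
We claim that, along any subsequence,
\begin{equation}\label{claim}
z_n\to z\ne0\quad\text{and}\quad\int_{t_n-1}^{t_n}d(u_n)\,dt\to0\qquad\Longrightarrow\qquad\mathcal I_n(t_n,z_n)\to0 .
\end{equation}
Translate $t_n$ to $0$. Let $u$ be a weak-$*$ limit point of $u_n$ on $(-1,0)\times\R^6$. Since $\T_n$ is divergence free for $e^{\lambda_n}dt\,dz$, we can pass to the limit in the weak form of \eqref{approx}. Also $\Delta u=0$, by weak lower semicontinuity. By Lemma \ref{rigid}, $u$ is a static mode, and it lies in $\HH_0$. As $J(q)\ne0$, we get $u=0$. Thus $u_n\rightharpoonup0$.

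By Lemma \ref{carleman},
\begin{equation}\label{kernel}
\K h(x,v)=\int\mathsf k(x,v,\zeta)h(x,\zeta)\,d\zeta+\mathsf k_0(x,v)\frac{m_h(r)}{r^2},\qquad|\mathsf k|\ls|v-\zeta|^{-1}+\br\zeta,\quad|\mathsf k_0|\ls1,
\end{equation}
locally uniformly in $(x,v)$. The kernels are continuous for $x\ne0$ and $\zeta\ne v$. In particular, $\K u_n\rightharpoonup0$.

The curves $Z_n$ converge in $C^1$ to a characteristic $Z$ of $\T_F$. It avoids the fixed point $z=0$. Let $\varrho_n,\varrho$ be the radii along $Z_n,Z$. At a zero of $\varrho$ the spatial velocity is nonzero, so $\varrho$ has finitely many zeros.

Let $\psi(s,x,v)$ be a spherically symmetric test function, supported where $s\in(-1,0)$ and $\varrho(s)>0$. The divergence theorem in the region $\{r<\varrho_n(s)\}$ gives
\[
\int_{r<\varrho_n(s)}e^{\lambda_n}\T_n(\psi u_n)\,dz\,ds=4\pi\iint\varrho_n^2\,\big[e^{\lambda_n}(A_n\hat v_1-\dot\varrho_n)\psi u_n\big](s,\varrho_ne_1,v)\,dv\,ds .
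\]
The left side tends to zero, by \eqref{approx} and the weak convergence just proved. Let $g$ be a weak-$*$ limit point of the bounded traces $g_n(s,v)=u_n(s,\varrho_n(s)e_1,v)$. These are symmetric about the $e_1$ axis, and the traces of the functions $\psi$ separate such functions. Hence $(A_0(\varrho)\hat v_1-\dot\varrho)g=0$. The first factor is nonzero for almost every $v$, so $g_n\rightharpoonup0$.

To evaluate $\K u_n$ along $Z_n$, rotate $Z_n(s)$ to $(\varrho_ne_1,(w,(|v|^2-w^2)^{1/2},0))$. These points converge when $\varrho(s)>0$. On compact subsets of $\{\varrho>0\}$, the corresponding kernels $\mathsf k$, multiplied by $e^{-\theta\br\zeta^{3/4}}$, converge in $L^1(ds\,d\zeta)$, by continuity and uniform integrability. Their pairing with $g_n$ therefore tends to zero. The contribution of $m_{u_n}$ tends to zero because $u_n\rightharpoonup0$. The omitted times have arbitrarily small measure. This proves \eqref{claim}.

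\step{Step 2: Summation in time.}
Let $\Omega=\{E_-\le E\le E_+\}$ with $E_->\min E$. This is a compact set that does not contain $0$. Since $\mathcal I_n$ is bounded, \eqref{claim} implies, by contradiction, that for each $\delta>0$ there is $C_\delta$ such that
\[
|\mathcal I_n(t,z)|\le\delta+C_\delta\int_{t-1}^td(u_n)\,ds
\]
for all large $n$, all $t\in[1-\tau_n,0]$ and all $z\in\Omega$.

Take $t\in I_n(S)$ and $z$ in a compact subset of $\{E_-<E<E_+\}$. Apply Duhamel's formula to \eqref{approx} over $\lceil S'/\kappa_n\rceil$ unit intervals. By \eqref{Econst} the characteristic stays in $\Omega$, where $\nu\ge c>0$. Since $\kappa_n\sum_{i\ge0}e^{-c\kappa_ni}\ls1$,
\[
|u_n(t,z)|\le Ce^{-cS'}+C\delta+C_\delta\kappa_n\int_{t-\lceil S'/\kappa_n\rceil}^td(u_n)\,ds+o(1).
\]
Let $n\to\infty$, and then $\delta\to0$ and $S'\to\infty$. By \eqref{nodiss}, $u_n\to0$ uniformly for $t\in I_n(S)$ and $z$ in compact subsets of $\R^6\setminus\{0\}$.

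\step{Step 3: The origin.}
By Step 2, \eqref{kernel} and the bound on $\|u_n\|_\theta$, we have $\K u_n\to0$ uniformly for $t\in I_n(S)$ and $z$ in any compact set. Duhamel's formula now gives $u_n(0)\to0$ locally uniformly on all of $\R^6$. The bound on $\|u_n\|_\theta$ controls the tails.
\end{proof}

\subsection{Maxwellian tails and the energy identity}
The functions $u_n$ need not lie in $\HH$. We first show that they do so up to a vanishing error.

\begin{lemma}[Improvement of the tails]\label{tails}
For every small sequence there is $C_0$ with the following property. For all $\delta,S>0$ and all large $n$,
\begin{equation}\label{tailbound}
|u_n|\le B_\delta:=C_0e^{-3\beta E/4}+\delta e^{-\theta E^{3/4}/2}\qquad\text{on }I_n(S)\times\R^6 .
\end{equation}
\end{lemma}
\begin{proof}
The assertion holds for large $\delta$. We assume it for some $\delta$ and all $S$, and prove it for $\delta/2$. A radius $R$ is fixed below, independently of $\delta$ and of $C_0\ge1$. We choose $C_0$ so that $|u_n|\le C_0e^{-3\beta E/4}$ on $\{E\le R\}$. Since $|u_n|\ls e^{-\theta E^{3/4}}$, the bound $|u_n|\le B_{\delta/2}$ also holds on some set $\{E\ge R_\delta\}$.

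Let $R\le E(z)\le R_\delta$ and $t\in I_n(S)$. Both summands of $B_\delta$ satisfy the hypothesis of Lemma \ref{lingain}, and $EG\ls e^{-\beta E/8}B_\delta$. Hence, on $I_n(S+S')$,
\[
|\K u_n|\ls(E^{-3/4}\nu+e^{-\beta E/8})B_\delta .
\]
Apply Duhamel's formula over a time $S'/\kappa_n$. By \eqref{Econst} and Corollary \ref{damping},
\[
|u_n(t,z)|\le Ce^{-c_\delta S'}+C\big(E^{-3/4}+e^{CE^{2/3}-\beta E/8}\big)B_\delta+o(1),
\]
where $C$ is independent of $\delta$ and $C_0$. Fix $R$ so that the middle term is at most $B_\delta/4$ for $E\ge R$. Taking $S'$ and then $n$ large, we get $|u_n(t,z)|\le B_\delta/2\le B_{\delta/2}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{liouville}]
Let $\bar u_n$ be the truncation of $u_n$ at $\pm C_0e^{-3\beta E/4}$. It is bounded in $\HH$. By Lemma \ref{tails}, $\|u_n-\bar u_n\|_*\to0$ uniformly on each $I_n(S)$.

\step{Step 1: An asymptotic energy identity.}
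Let $|u|\ls e^{-3\beta E/4}$. By Lemma \ref{lingain}, $|u(\K-\nu)u|/G\ls e^{-\beta E/2}$. Using $\mathbf{(Q1)}$ and \eqref{K}, we find
\begin{equation}\label{energy}
2\int\frac{e^{\lambda_0}u(\K-\nu)u}{\beta G}\,dz=-\mathcal D(u)+2\int_0^\infty A_0(2r\mu_0'+1)\,\delta\lambda_u\,\delta\dot\lambda_u\,dr,
\end{equation}
where
\[
\mathcal D(u)=\frac\sigma{2\beta}\int e^{\lambda_0+\mu_0}\frac{V|\Delta u|^2}{GG_*}\,d\omega\,dv_*\,dz\gtrsim d(u).
\]
Indeed, the gravitational part of $\K$ contributes $-2\int e^{\lambda_0+\mu_0}(A_0\,\delta\mu_u'\,j_u+\delta\dot\lambda_u\,p_u)\,dx$, in which the two terms containing $p_uj_u$ cancel.

Let $0\le\psi\le1$ be a smooth compactly supported cutoff. By Lemma \ref{conservation}, \eqref{approx} and $|\T_nE_n|\ls\kappa_n\eps_nE_n$,
\[
\frac d{dt}\int\frac{e^{\lambda_n}\psi(E_n)u_n^2}{\beta_nG_n}\,dz=2\kappa_n\int\frac{e^{\lambda_0}\psi(E)\bar u_n(\K-\nu)\bar u_n}{\beta G}\,dz+o(\kappa_n)
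\]
on $I_n(S)$. By \eqref{balance}, $\partial_t\,\delta\lambda_{u_n}=(A_n/A_0)\,\delta\dot\lambda_{u_n}$. Hence
\[
\kappa_n\frac d{dt}\int_0^\infty A_0(2r\mu_0'+1)(\delta\lambda_{u_n})^2dr=2\kappa_n\int_0^\infty A_0(2r\mu_0'+1)\,\delta\lambda_{\bar u_n}\delta\dot\lambda_{\bar u_n}\,dr+o(\kappa_n).
\]
Subtract these identities and integrate in time. Let $n\to\infty$ and then $\psi\to1$. The error due to $\psi$ is at most $C(1+S)\int(1-\psi(E))e^{-\beta E/2}dz$. By \eqref{energy},
\begin{equation}\label{asym}
\A(\bar u_n(t_2))-\A(\bar u_n(t_1))+\kappa_n\int_{t_1}^{t_2}\mathcal D(\bar u_n)\,dt\to0,
\end{equation}
uniformly for $t_1\le t_2$ in $I_n(S)$. By \eqref{approx}, the distance from $\bar u_n(0)$ to $\HH_0$ tends to zero. Since $q\in\PP$,
\begin{equation}\label{almostpos}
\liminf_{n\to\infty}\A(\bar u_n(0))\ge0 .
\end{equation}

\step{Step 2: Conclusion.}
Choose $S_n\to\infty$, with $S_n\le\kappa_n\tau_n$, so slowly that \eqref{asym} and $\|u_n-\bar u_n\|_*\to0$ hold uniformly on $I_n(S_n)$. There we have $d(u_n)\ls\mathcal D(\bar u_n)+o(1)$ and $\kappa_n\int\mathcal D(\bar u_n)\,dt\le C$.

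By the pigeonhole principle, the earlier half of $I_n(S_n)$ contains an interval of length $\sqrt{S_n}/\kappa_n$ on which $\kappa_n\int\mathcal D(\bar u_n)\,dt\to0$. Let $t_n$ be its right endpoint. Then $u_n(t_n+\cdot)$ is a small sequence satisfying \eqref{nodiss}. Since $J(q)\ne0$ by Theorem \ref{thm1}, Lemma \ref{observe} gives $\|u_n(t_n)\|_*\to0$. By dominated convergence, $\A(\bar u_n(t_n))\to0$.

Now \eqref{asym} and \eqref{almostpos} give $\kappa_n\int_{t_n}^0\mathcal D(\bar u_n)\,dt\to0$. As $\kappa_nt_n\to-\infty$, the original sequence satisfies \eqref{nodiss}. Lemma \ref{observe} completes the proof.
\end{proof}

\section{Nonlinear relaxation and the island of stability}

\subsection{Data with the mass and particle number of the star}
\begin{proposition}\label{fixed}
Let $\mathscr C\subset\PP$ be compact. There is $c_0\in(0,1)$ such that for all $\theta>0$ and $k\ge2$ there are $\eps,C>0$ with the following property. Let $q\in\mathscr C$ with $\kappa>0$. Let $f^\circ$ be admissible, with the mass and particle number of $F_q$, and let $\|f^\circ-F_q\|_\theta\le\eps\kappa$. Then the solution is global and
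\[
\|f(t)-F_q\|_{c_0\theta}\le C(1+\kappa t)^{-k}\|f^\circ-F_q\|_\theta .
\]
\end{proposition}
\begin{proof}
\step{Step 1: The barrier.}
Write $f=\kappa(G+h)$. Put
\[
\gamma(t)=\frac12+\frac1{2(1+\kappa t)},\qquad\phi_t(\xi)=\theta\xi+k\log\big(1+\kappa te^{-\theta\xi/(10k)}\big),\qquad B=e^{-\phi_t((\gamma E)^{3/4})},
\]
and let $Y(t)=\sup_{0\le s\le t}\|h(s)/B(s)\|_\infty$. We have $\frac9{10}\theta\le\partial_\xi\phi_t\le\theta$ and $e^{-\phi_t(0)}=(1+\kappa t)^{-k}$. By \eqref{starbounds},
\begin{equation}\label{Bbounds}
e^{-\theta E^{3/4}}\le(1+\kappa t)^kB\le e^{-c_0\theta H^{3/4}},
\end{equation}
where $c_0$ depends only on $\mathscr C$. Thus $Y(0)\le\|h(0)\|_\theta$ and $\|h(t)\|_*\ls Y(t)(1+\kappa t)^{-k}$.

Suppose that $Y(t)\le\eps_1$, with $\eps_1$ small. By \eqref{TE}, $E$ varies by at most a factor $2$ along each characteristic on $[0,t]$, and
\begin{equation}\label{gammaE}
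\T_f(\gamma E)\le-\frac{\kappa E}{4(1+\kappa t)^2}.
\end{equation}
Since $\phi_t$ is increasing in $\xi$, it follows that $\T_fB\ge-k\kappa e^{-cE^{3/4}}B$.

Lemmas \ref{lingain} and \ref{quadgain} apply to $B$, uniformly in $t$. Together with \eqref{N} they give $|\mathcal N|\ls Y^2(1+\kappa t)^{-k}B$. By \eqref{pert}, the function $g=h/B$ therefore satisfies
\begin{equation}\label{key}
\frac d{dt}|g|+\kappa\nu|g|\le C\kappa Y\big[E^{-3/4}\nu+e^{-cE^{3/4}}+Y(1+\kappa t)^{-k}\big]
\end{equation}
along characteristics. In particular,
\begin{equation}\label{growth}
Y(t)\le e^{C\kappa t}Y(0).
\end{equation}
By Corollary \ref{damping}, \eqref{key} also gives
\[
|g(t,z)|\le Y(0)+CY(t)\big[E^{-3/4}+e^{CE^{2/3}-cE^{3/4}}+Y(t)\big].
\]
After decreasing $\eps_1$, we can therefore fix $R$ such that
\begin{equation}\label{high}
|g(t,z)|\le Y(0)+\tfrac12Y(t)\qquad\text{whenever }E(z)\ge R .
\end{equation}

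\step{Step 2: Continuity of $Y$.}
The function $Y$ is nondecreasing and lower semicontinuous, hence left continuous. Let $Y(t_0)\le\eps_1$, and restart the iteration \eqref{iteration} at $t_0$. By \eqref{itertime}, \eqref{lipschitz} and \eqref{gammaE}, all iterates satisfy $\T_{f_n}(\gamma E)\le0$ on a common short interval. There $\T_{f_n}B\ge-CB$, and Lemma \ref{quadgain} gives
\[
|\T_{f_n}(f_{n+1}-F)|\le C|f_{n+1}-F|+C\big(1+\|(f_n-F)/B\|_\infty\big)^2B .
\]
These constants may depend on the solution and on $t_0$. By induction on $n$ and passage to the limit, $Y(t)\le Y(t_0)+C(t-t_0)$ for $t$ slightly larger than $t_0$. So $Y$ is continuous at $t_0$.

\step{Step 3: The a priori estimate.}
We claim that there are $\eps_2\in(0,\eps_1)$ and $C_2\ge1$, independent of $q$, $f^\circ$ and $T$, such that
\begin{equation}\label{apriori}
Y(T)\le\eps_2\quad\Longrightarrow\quad Y(T)\le C_2Y(0).
\end{equation}
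Otherwise there are parameters $q_n\to q\in\mathscr C$, solutions and times $T_n$ with $y_n:=Y_n(T_n)\to0$ and $Y_n(0)/y_n\to0$. By \eqref{high}, the value $y_n$ is attained by $|g_n|$ at a point $(t_n,z_n)$ with $E_n(z_n)\le R$. By \eqref{growth}, $\kappa_nt_n\to\infty$. Put
\[
\tilde\eps_n=y_n(1+\kappa_nt_n)^{-k},\qquad u_n(t)=h_n(t_n+t)/\tilde\eps_n,\qquad-t_n/2\le t\le0 .
\]
By \eqref{Bbounds}, $\|u_n(t)\|_{c_0\theta}\le2^k$ and $|u_n(0,z_n)|\ge e^{-\theta R^{3/4}}$. This is a small sequence at $q$ which contradicts Proposition \ref{liouville}. So \eqref{apriori} holds.

Take $\eps=\eps_2/(2C_2)$. By Step 2 and \eqref{apriori}, $Y\le C_2Y(0)$ on the whole interval of existence. The solution is global by Proposition \ref{local}, and \eqref{Bbounds} gives the estimate.
\end{proof}

\subsection{Proof of the stability theorem}
\begin{proof}[Proof of Theorem \ref{thm2}]
\step{Step 1: The final star.}
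For $q=(\kappa,b)\in\mathscr C$, consider the map
\[
(\alpha,\tilde b)\longmapsto\kappa^{-1}(M,N)(F_{(\kappa e^\alpha,\tilde b)}).
\]
By Lemma \ref{stars}, this map and its differential extend continuously to $\kappa=0$. Its Jacobian at $(0,b)$ is $J(q)$, which is bounded away from zero on $\mathscr C$.

Put $\eta=\|f^\circ-F_q\|_\theta/\kappa$. Then $\kappa^{-1}|(M,N)(f^\circ)-(M,N)(F_q)|\ls\eta$. The inverse function theorem, applied uniformly in $q$, gives a star $F_\infty$ with the mass and particle number of $f^\circ$ and with $|\alpha|+|\tilde b-b|\ls\eta$. Hence $\|F_\infty-F_q\|_\theta\ls\kappa\eta$. For small $\eps$, its parameter lies in a fixed compact subset of $\PP$, and its amplitude is comparable to $\kappa$.

\step{Step 2: Decay.}
Apply Proposition \ref{fixed} to $F_\infty$ with $k=2$. This fixes $\eps$, and gives global existence and decay in $\|\cdot\|_{c_0\theta}$. For any $k\ge2$, the smallness condition of Proposition \ref{fixed} for the pair $(c_0\theta,k)$ then holds at time $S_k/\kappa$, with $S_k$ independent of the solution. Restarting there gives \eqref{decay} with $\theta'=c_0^2\theta$. The convergence of $\lambda,\mu$ follows from \eqref{lipschitz}.

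\step{Step 3: Geometry.}
No sphere of symmetry is trapped, because the gradient of $r$ has squared length $e^{-2\lambda}>0$. Along a causal geodesic let $v^0=\br v$ in the timelike case and $v^0=|v|$ in the null case. The identity \eqref{TE} for $F_\infty$ holds with $v^0$ in place of $\br v$. Since $\|f-F_\infty\|_*$ is integrable in time, $\br xv^0$ stays between two positive constants. The affine parameter $s$ therefore satisfies
\[
ds/dt=e^\mu/v^0\sim\br x^2\gtrsim1+|dr/dt| .
\]
So $t$, $r$ and $v$ remain bounded while $s$ is bounded, and the geodesic is future complete.
\end{proof}

\begin{proof}[Proof of Corollary \ref{island}]
By Theorem \ref{thm1}, $\mathscr C=[0,\kappa_0]\times\{b\}$ is contained in $\PP$ for some $\kappa_0>0$. By Lemma \ref{stars},
\[
\|\kappa\phi-F_{(\kappa,b)}\|_\theta\le\kappa\big(\|\phi-e^{-bH}\|_\theta+C\kappa\big).
\]
For small $\eps$, the datum $\kappa\phi$ is admissible and Theorem \ref{thm2} applies.
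\end{proof}

\section{Instability of stars that do not maximize entropy}
\begin{proof}[Proof of Theorem \ref{thm3}]
\step{Step 1: Data with larger entropy.}
By Theorem \ref{thm1} and density, there is $h\in\HH_0\cap C_c^\infty$ with $\A(h)<0$. Choose $g_1,g_2\in\HH\cap C_c^\infty$ whose images under $(\delta M,\delta N)$ are linearly independent. The implicit function theorem gives data
\[
f^\circ=F+\kappa(sh+\alpha_1g_1+\alpha_2g_2),\qquad\alpha_i=O(s^2),
\]
with the mass and particle number of $F$. For small $s\ne0$ they are admissible and satisfy $f^\circ\ge F/2$. By Lemma \ref{second}, $\mathcal S(f^\circ)>\mathcal S(F)$. Let $f_n^\circ$ correspond to a sequence $s_n\to0$.

On bounded time intervals the solutions satisfy $f\ge ce^{-CH}$, because the loss rate is bounded and $|\T_fH|\ls H$. This justifies the $H$-theorem,
\begin{equation}\label{Hthm}
\frac d{dt}\mathcal S(f)=\frac\sigma4\int e^{\lambda+\mu}V(f'f_*'-ff_*)\log\frac{f'f_*'}{ff_*}\,d\omega\,dv_*\,dz\ge0 .
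\end{equation}

\step{Step 2: Choice of late times.}
Suppose that $\sup_t\|f_n(t)-F\|_{2\theta}\to0$ along a subsequence, for some $\theta>0$. By Proposition \ref{local}, these solutions are global for large $n$. Write $f_n=\kappa(G+h_n)$, and put
\[
B=e^{-\theta E^{3/4}},\qquad\eps_n=\limsup_{t\to\infty}\|h_n(t)/B\|_\infty .
\]
Then $|h_n|\le o(1)B^2$ and $\eps_n\to0$. If $\eps_n$ were zero, $\mathcal S(f_n(t))$ would tend to $\mathcal S(F)$, contrary to Step 1. So $\eps_n>0$.

The entropy of $f_n$ is bounded and nondecreasing. We can therefore choose $t_n\ge2\eps_n^{-1/2}$ and $z_n$ such that
\[
\sup_{t\ge t_n/2}\|h_n(t)/B\|_\infty\le2\eps_n,\qquad|h_n/B|(t_n,z_n)\ge\frac{\eps_n}2,\qquad\mathcal S(f_n(t_n))-\mathcal S(f_n(t_n/2))\le\eps_n^3 .
\]

\step{Step 3: The energies $e_n=E(z_n)$ are bounded.}
Since $|h_n|\le o(1)B^2$, we have $\eps_n\le e^{-\theta e_n^{3/4}}$ for large $n$. Follow the characteristic through $(t_n,z_n)$ backwards for a time $\eps_n^{-1/2}$. By \eqref{TE}, $E$ changes by a factor $1+o(1)$, and $|\T_{f_n}B|\ls\eps_nEB$. As in \eqref{key}, the function $g=h_n/(\eps_nB)$ satisfies
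\[
\frac d{dt}|g|+\kappa\nu|g|\ls E^{-3/4}\nu+e^{-\beta E/2}+\eps_nE .
\]
Corollary \ref{damping} gives
\[
1\ls\exp\big(-\kappa\lfloor\eps_n^{-1/2}\rfloor e^{-Ce_n^{2/3}}\big)+e_n^{-3/4}+e^{Ce_n^{2/3}}\big(e^{-\beta e_n/4}+\eps_ne_n\big).
\]
The right side tends to zero along any subsequence on which $e_n\to\infty$. Hence $e_n$ is bounded.

\step{Step 4: Conclusion.}
The functions $u_n(t)=h_n(t_n+t)/\eps_n$, $-t_n/2\le t\le0$, form a small sequence at $q$. By Step 3, $\|u_n(0)\|_*\ge c>0$. Since the $f_n$ are uniformly bounded, the right side of \eqref{Hthm} is at least $c\int V|f'f_*'-ff_*|^2$. Moreover, with $f=f_n$ and $u=u_n$ at corresponding times,
\[
f'f_*'-ff_*=\kappa^2\eps_n\big[\Delta u+\eps_n(u'u_*'-uu_*)\big].
\]
It follows that $\int_{I_n(S)}d(u_n)\,dt\ls\eps_n+S\eps_n^2$ for each $S$ and large $n$. Lemma \ref{observe} gives $\|u_n(0)\|_*\to0$, a contradiction.
\end{proof}

\section{Appendix: a Carleman-type inequality}
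\begin{lemma}\label{carleman}
Inequality \eqref{carl} holds. Moreover, $Q^+(G,h)(x,v)=\int\mathsf k^+(x,v,u)h(x,u)\,du$, where $\mathsf k^+$ is continuous for $u\ne v$ and $0\le\mathsf k^+\ls|v-u|^{-1}$.
\end{lemma}
\begin{proof}
Here we write $P=(\br v,v)$ and use the Minkowski product with $P\cdot P=1$. The invariant form of the collision integral \cite{CK,St} is
\[
\int V\Phi\,d\omega\,dv_*=\frac1{\br v}\int\mathfrak s\,\Phi\,\delta^4(P+P_*-P'-P_*')\frac{dv_*}{\br{v_*}}\frac{dv'}{\br{v'}}\frac{dv_*'}{\br{v_*'}},\qquad\mathfrak s=2+2P'\cdot P_*' .
\]
Put $u=v_*'$, $\ell=\br{v'}$ and $D=P-P_*'$. Integration in $v_*$ leaves the factor $2\delta(D\cdot D-2P'\cdot D)$, restricted to $\ell\ge\br v+1-\br u$.

Use polar angles $(\vartheta,\varphi)$ for $v'$ about the axis $v-u$. Then $dv'/\br{v'}=|v'|\,d\ell\,d\cos\vartheta\,d\varphi$, and the argument of $\delta$ is affine in $\cos\vartheta$ with slope $2|v'||v-u|$. Therefore
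\[
\int V\Phi\,d\omega\,dv_*=\frac1{\br v}\int\frac{du}{\br u|v-u|}\int_{\Sigma(v,u)}\int_0^{2\pi}\mathfrak s\,\Phi(\ell,u)\,d\varphi\,d\ell,
\]
where $\Sigma(v,u)$ is the set of $\ell\ge\max(1,\br v+1-\br u)$ such that
\[
(2\ell D^0-D\cdot D)^2\le4(\ell^2-1)|v-u|^2 .
\]
Since $\mathfrak s\le4\ell\br u$, we obtain \eqref{carl}.

Taking $\Phi=G(x,v')h(x,u)$ gives the kernel and its bound. For $u\ne v$ we have $|D^0|<|v-u|$, so equality holds in the last display for at most two values of $\ell$. Continuity of the kernel then follows by dominated convergence.
\end{proof}

\end{document}
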